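# Sublogarithmic approximations for small-set expansion, size-constrained cuts and Unique Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(\log^{5/6}s)$-approximation for the least-expanding set of at most $s$ vertices in a weighted graph. The size bound is met exactly. For polynomially small sets, no ratio $o(\log n)$ was known, even with a constant-factor violation of the size bound. The same method gives sublogarithmic approximations for Unique Games over arbitrary alphabets, for size-constrained minimum cuts, and for balanced $k$-partitioning with arbitrary $k$. We also improve the ratio for graph partitioning with $r$ moves from $O(r)$ to $O(\log r)$.

## 1. Introduction

Graphs are undirected, with $n$ vertices and nonnegative edge weights $c$. We write $\delta(S)$ for the weight of the edges leaving $S$.

Behbahani, Dalirrooyfard, Fata and Nevmyvaka [1] introduced *$r$-move $k$-partitioning*: given a $k$-partition with one fixed terminal in each part, move at most $r$ other vertices so as to minimize the cut. They gave a $3(r+1)$-approximation. They asked whether one can match the $O(\log n)$ ratio known for a special case, *Min $r$-size $s$-$t$ cut*, in which the source side of the cut may have at most $r$ vertices.

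The ratio $O(\log n)$ is itself a long-standing barrier for cuts with size constraints. The basic such problem is *small-set expansion*:
$$\Phi_s=\min\{\delta(S)/|S| : 0<|S|\le s\}.$$
Arora, Rao and Vazirani [2] obtained ratio $O(\sqrt{\log n})$ for $s=n/2$. The extensions of their method to small sets, to many parts and to large alphabets all return to $\log n$ when the additional parameter is polynomial in $n$.

### Previous and new ratios

| Problem | Previous ratios | This paper |
|---|---|---|
| Small-set expansion, output size $\le s$ | $O(\log n)$ [3] | $O(\log^{5/6}s)$ |
| Small-set expansion, output size $O(s)$ | $O(\sqrt{\log n\log(n/s)})$ [4], $O(\log s)$ [5] | $O(\log^{5/6}s)$ |
| Unique Games, alphabet size $k$ | $O(\log n)$ [6], $O(\sqrt{\log n\log k})$ [7] | $\log^{5/6+o(1)}n$ |
| Min $r$-size $s$-$t$ cut | $O(\log n)$, $r+1$ [8] | $O(\log^{5/6}r)$ |
| Threshold minimum cut | $O(\log n)$ [9] | $O(\log^{5/6}n)$ |
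| Min-sum and min-max balanced $k$-partitioning, bicriteria | $O(\log n)$ [10], $O(\log(n/k))$ [5], $O(\sqrt{\log n\log k})$ [11, 4] | $O(\log^{5/6}(n/k))$ |
| $r$-move $k$-partitioning | $3(r+1)$ [1] | $O(\log r)$ |

Better bounds for small-set expansion are known in special regimes: when the optimal cut has few edges [12], when $s$ is very small [13], and when the optimal conductance is large [14, 15]. To our knowledge, no earlier algorithm has worst-case ratio $o(\log n)$ for any $s=n^{\beta}$ with fixed $0<\beta<1$.

All algorithms below are randomized, run in polynomial time, and succeed with high probability.

**Theorem 1 (small-set expansion).** Given $s\ge2$, one can find a nonempty set $T$ with $|T|\le s$ and $\delta(T)/|T|\le O(\log^{5/6}s)\,\Phi_s$.

A *unique game* is a weighted graph with a permutation $\pi_{uv}$ of $[k]$ on each edge. A labeling $\ell$ violates the edge $uv$ if $\ell(v)\ne\pi_{uv}(\ell(u))$.

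**Theorem 2 (Unique Games).** For every alphabet size, one can find a labeling whose violated weight is at most $O(\log^{5/6}n\,(\log\log n)^{5/2})$ times the minimum.

In *threshold minimum cut*, one must separate at least a given number of terminals from a root. Duan [9] asked for a ratio below $O(\log n)$.

**Theorem 3 (exact budgets).** Min $r$-size $s$-$t$ cut has an $O(\log^{5/6}r)$-approximation for $r\ge2$. Threshold minimum cut has an $O(\log^{5/6}n)$-approximation. Neither algorithm violates the constraint.

**Theorem 4 (balanced partitioning).** Fix $\varepsilon>0$ and let $s=\lceil n/k\rceil\ge2$. One can find $k$ parts of size at most $(2+\varepsilon)s$ whose cost is $O_\varepsilon(\log^{5/6}s)$ times that of the best partition into $k$ parts of size at most $s$. The cost may be either the sum or the maximum of the boundaries of the parts.

**Theorem 5 (limited moves).** For $r\ge2$, $r$-move $k$-partitioning has an $O(\log r)$-approximation, with $k$ part of the input.

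Theorem 5 answers the question of [1] by a separate, simpler argument. We do not obtain $o(\log r)$ for that general problem, and we do not improve the ratios for Minimum Bisection or Multicut.

### The method

Let $L\approx\log s$, and let $\Lambda$ be a parameter. We solve a semidefinite relaxation with triangle inequalities. Using heat kernels of auxiliary graphs, we replace its vectors by nonnegative vectors whose coordinates are sparse. A concavity argument gives one of two outcomes.

* The coordinates are sparse enough, and the relaxation value has grown by a factor $O(L/\Lambda)$.
* The supports are too large by a factor $e^{O(\Lambda)}$, and the value has grown only by a constant factor.

A smoothing lemma then extracts a cut with a further loss of $O(\sqrt L)$, while preserving sparsity. In the second outcome, a Gaussian partition removes the excess size at a loss of $O(\sqrt\Lambda)$. The two ratios are $L^{3/2}/\Lambda$ and $\sqrt{L\Lambda}$. Both equal $L^{5/6}$ when $\Lambda=L^{2/3}$.

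The use of return probabilities to obtain sparse vectors comes from [16, 15, 17]. The smoothing lemma takes the place of the structure theorem of [2]. Its proof adapts the Gaussian projection argument behind the Johnson–Lindenstrauss extension theorem [18]. The relaxation and the final Gaussian step follow the ideas of [7, 4].

## 2. Preliminaries

A *rooted graph* has vertex set $V\cup\{o\}$, and the sets we cut out are subsets of $V$. An ordinary graph is given an isolated root. For vertex weights $\mu$, put $\mu(S)=\sum_{v\in S}\mu_v$. For a nonzero vector $a$, put $\hat a=a/\|a\|$.

A *configuration* consists of linearly independent vectors $z_v$ for $v\in V$, together with $z_o=0$, such that $d(u,v)=\|z_u-z_v\|^2$ is a metric on $V\cup\{o\}$. Write
$$x_v=\|z_v\|^2,\qquad \mathcal E=\sum_{uv}c_{uv}\,d(u,v).$$
The configuration is *$(\mu,Q)$-spread* if $\sum_v\mu_v\hat z_v\hat z_v^{\mathsf T}\preceq QI$. Since $AA^{\mathsf T}$ and $A^{\mathsf T}A$ have the same norm, this is equivalent to the semidefinite constraint
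$$\big(\sqrt{\mu_u\mu_v}\,\langle z_u,z_v\rangle\big)_{u,v\in V}\ \preceq\ Q\operatorname{diag}(x).\tag{1}$$

For $S\subseteq V$ and a tiny $\zeta>0$, consider the Gram matrix
$$G_S=\mathbf 1_S\mathbf 1_S^{\mathsf T}+\zeta\Big(I+\frac{\mathbf 1\mathbf 1^{\mathsf T}}{4|V|}\Big).$$
It is positive definite and satisfies the triangle inequalities strictly. It satisfies (1) strictly whenever $\mu(S)\le Q$ and $\max_v\mu_v\le2Q/3$. Its value $\mathcal E$ tends to $\delta(S)$ as $\zeta\to0$.

Each semidefinite program below therefore contains a ball of radius $2^{-\mathrm{poly}}$ around some $G_S$, and the ellipsoid method finds an exactly feasible configuration. Its distances are at least $2^{-\mathrm{poly}}$. Computing matrix exponentials and square roots to polynomially many bits thus affects only constants.

To *guess* a bound $B$ for an optimum means to try polynomially many values, one of which lies between the optimum and twice the optimum, and to keep the best valid output. If the optimum is zero, we use a positive $B$ so small that the guarantee forces cost zero. Constant success probabilities are amplified by repetition.

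## 3. Sparse vectors from heat kernels

In Sections 3 and 4, fix an $(\eta,Q)$-spread configuration with all $\eta_v\ge1$. Put $X=\sum_v\eta_vx_v$, and let $L\ge\max(1,\ln Q)$. Choose $\Lambda>0$, $q\ge1$ and an integer $J\ge1$ with $q^J\Lambda\ge L$. Define
$$\theta_0=J+2,\quad m_0=Qe^{(J+1)\Lambda},\qquad\quad \theta_j=q^j,\quad m_j=Qe^{-q^{j-1}\Lambda}\quad(1\le j\le J),$$
and put $\kappa_j=3(J+1)\theta_j$. Only the application to Unique Games needs $J>1$.

**Lemma 3.1.** One can compute an index $j\in\{0,\dots,J\}$ and nonzero vectors $y_v$ with nonnegative coordinates such that, with $y_o=0$ and $M=\sum_v\eta_v\|y_v\|^2$,
$$\|y_u-y_v\|^2\le d(u,v)\quad(u,v\in V\cup\{o\}),\qquad M\ge X/\kappa_j,\qquad \Big\|\sum_v\eta_vy_v\Big\|^2\le m_jM.$$

**Proof.** We first satisfy the distance constraints on average, and then satisfy all of them at once.

*Step 1.* Let $D$ be any positive weights on the pairs of $V\cup\{o\}$. We find an index $j$ and nonzero nonnegative vectors with
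$$\sum D_{uv}\|y_u-y_v\|^2\le\sum D_{uv}d(u,v),\qquad M=X/\theta_j,\qquad\Big\|\sum_v\eta_vy_v\Big\|^2\le m_jM.\tag{2}$$

Let $\Delta_D$ be the matrix of the quadratic form $\sum D_{uv}(f(u)-f(v))^2$ on functions with $f(o)=0$. Put
$$\mathcal L=\operatorname{diag}(\eta)^{-1/2}\,\Delta_D\,\operatorname{diag}(\eta)^{-1/2}.$$
Its off-diagonal entries are nonpositive, so $e^{-t\mathcal L}$ is entrywise nonnegative for $t\ge0$. Also $\mathcal L\sqrt\eta\ge0$ entrywise. Differentiating in $t$ gives $e^{-t\mathcal L}\sqrt\eta\le\sqrt\eta$ entrywise.

Define
$$y_v^t(i)=\sqrt{x_i/\eta_v}\,\big(e^{-t\mathcal L/2}\big)_{iv}\quad(i\in V),\qquad \Theta(t)=\operatorname{tr}\big(\operatorname{diag}(x)e^{-t\mathcal L}\big).$$
The vectors $y_v^t$ are nonzero and nonnegative, and
$$\sum_v\eta_v\|y_v^t\|^2=\Theta(t),\qquad\sum D_{uv}\|y_u^t-y_v^t\|^2=-\Theta'(t),\qquad\Big\|\sum_v\eta_vy_v^t\Big\|^2\le X.\tag{3}$$

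Let $\psi(t)=\ln(X/\Theta(t))$. Since $\Theta$ is a nonnegative combination of exponentials, $\psi$ is concave. Since $\eta\ge1$, we have $\psi(0)\ge0$.

Let $\sigma$ be the left side of (1) for $\mu=\eta$, and put $\varphi=X^{-1}\sum D_{uv}d(u,v)$. Then $\sigma\succeq0$, $\operatorname{tr}\sigma=X$ and $\operatorname{tr}(\sigma\mathcal L)=\varphi X$. By (1), and by Jensen's inequality in an eigenbasis of $\mathcal L$,
$$Q\,\Theta(t)\ge\operatorname{tr}(\sigma e^{-t\mathcal L})\ge Xe^{-t\varphi}.$$
Thus $\psi(t)\le\ln Q+t\varphi$.

Set $t_i=(J+1-i)\Lambda/\varphi$ for $0\le i\le J+1$. Let $j\ge0$ be the least index with
$$\psi(t_{j+1})\ge\ln Q-q^j\Lambda.$$
The index $J$ qualifies, because $t_{J+1}=0$. If $j=0$, then $\psi(t_0)\le\ln Q+(J+1)\Lambda$. If $j\ge1$, minimality gives $\psi(t_j)<\ln Q-q^{j-1}\Lambda$. In both cases,
$$e^{\psi(t_j)}\le m_j,\qquad\psi(t_j)-\psi(t_{j+1})\le\theta_j\Lambda.$$
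Concavity gives $-\Theta'(t_j)/\Theta(t_j)=\psi'(t_j)\le\theta_j\varphi$. By (3), rescaling $y^{t_j}$ so that $M=X/\theta_j$ proves (2).

*Step 2.* We use multiplicative weights as in [19]. Let $\nu$ be the number of pairs, and start with loads $a_{uv}=0$. Repeat the following.

1. Apply Step 1 with $D_{uv}=e^{a_{uv}}/d(u,v)$, and put $\ell_{uv}=\|y_u-y_v\|^2/d(u,v)$.
2. Give this family of vectors the weight $p=\min(1,1/\max_{uv}\ell_{uv})$.
3. Increase each $a_{uv}$ by $p\ell_{uv}$.

Stop when the total weight $P$ reaches $1+\ln\nu$.

By (2) and the inequality $e^a\le1+2a$ on $[0,1]$, an iteration multiplies $\sum e^{a_{uv}}$ by at most $1+2p$. Every final load is therefore at most $\ln\nu+2P\le3P$. Each iteration has $p=1$ or raises some load by $1$, so there are $O(\nu P)$ iterations.

Some index $j$ accounts for weight at least $P/(J+1)$. Keep the families with this index, scale each by $\sqrt{p/(3P)}$, and concatenate them. Squared norms add under concatenation, so all three conclusions follow. ∎

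## 4. Smoothing and rounding

Lemma 3.1 bounds $\|y_u-y_v\|$ by $\sqrt{d(u,v)}$. Rounding needs a bound that is linear in $d(u,v)$. The next lemma obtains one while moving each vector only slightly.

**Lemma 4.1 (smoothing).** Let $(V,d)$ be a finite metric space, let $a_v$ be nonzero vectors, and let $\rho>0$ and $0<\tau\le1/2$. Put
$$\mathcal N(v)=\{w:d(v,w)\le\rho\|a_w\|\}.$$
Suppose that for every $v$ we have $|\mathcal N(v)|\le N$, and $\|a_w-a_v\|\le\tau\|a_v\|$ for all $w\in\mathcal N(v)$. Then one can compute vectors $Y_v$ with
$$\|Y_v-a_v\|\le3\tau\|a_v\|,\qquad\|Y_u-Y_v\|\le O\big(\rho^{-1}\sqrt{\log(N/\tau)}\big)\,d(u,v).$$

**Proof.** Let $b=\sqrt{2\ln(2N/\tau)}$, and let $[t]_b$ be the point of $[-b,b]$ nearest to $t$. For a standard Gaussian vector $g$, define
$$F_v(g)=\max_{w\in V}\Big\{\|a_w\|\big(b+[\langle g,\hat a_w\rangle]_b\big)-\frac{2b}{\rho}\,d(v,w)\Big\}.$$
This function is Lipschitz and piecewise linear in $g$. Gaussian integration by parts lets us define
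$$Y_v=\mathbb E[g\,F_v(g)]=\mathbb E[\nabla F_v(g)].$$

The first expression gives the Lipschitz bound. By the triangle inequality, $|F_u(g)-F_v(g)|\le(2b/\rho)d(u,v)$. For every unit vector $e$, Cauchy–Schwarz then gives
$$\langle e,Y_u-Y_v\rangle=\mathbb E\big[\langle e,g\rangle(F_u(g)-F_v(g))\big]\le(2b/\rho)\,d(u,v).$$

The second expression gives the approximation bound. The term $w=v$ is nonnegative, so every maximizer lies in $\mathcal N(v)$. Almost everywhere, $\nabla F_v$ therefore equals $a_w$ for some $w\in\mathcal N(v)$, or equals zero. It is zero only if $|\langle g,\hat a_w\rangle|\ge b$ for some $w\in\mathcal N(v)$, which has probability at most $2Ne^{-b^2/2}=\tau$. Hence $\|Y_v-a_v\|\le2\tau\|a_v\|$.

The algorithm averages $gF_v(g)$ over polynomially many samples, using the same samples for all $v$. Since $0\le F_v\le4b\|a_v\|$, Chebyshev's inequality bounds all sampling errors by $\tau\|a_v\|$ with high probability. The sample average of $gg^{\mathsf T}$ is at most $2I$ with high probability, so the Cauchy–Schwarz argument also applies to the sample averages. ∎

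Given vectors $Z_v$, define
$$\operatorname{cost}(T)=\delta(T)+\sum_{uv:\,u,v\in T}c_{uv}\|Z_u-Z_v\|.$$

**Proposition 4.2.** Fix $\varepsilon\in(0,1]$. One can compute an index $j$, a nonempty set $T\subseteq V$, and vectors $Z_v$ with $\|Z_v-\hat z_v\|\le\varepsilon$, such that
$$\eta(T)\le64m_j,\qquad\frac{\operatorname{cost}(T)}{\eta(T)}\le O_\varepsilon(\kappa_j\sqrt L)\,\frac{\mathcal E}{X},\qquad\frac{|T|}{\eta(T)}\le O(\kappa_j)\,\frac{\sum_vx_v}{X}.$$

**Proof.** Take $j$, $y$ and $M$ from Lemma 3.1. Put $m=m_j$ and $r_v=\|y_v\|^2$. Note that $r_v\le d(v,o)=x_v$. We use two consequences of the triangle inequality, valid for $\|a\|\ge\|a'\|>0$:
$$\|\hat a-\hat a'\|\le\frac{2\|a-a'\|}{\|a\|},\qquad\Big\|\frac a{\sqrt{\|a\|}}-\frac{a'}{\sqrt{\|a'\|}}\Big\|\le\frac{2\|a-a'\|}{\sqrt{\|a\|}}.\tag{4}$$

*Smoothing.* Let $\rho$ be a small constant depending on $\varepsilon$. If $d(v,w)\le\rho r_w$, then
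$$\|y_v-y_w\|\le\sqrt\rho\,\|y_w\|,\qquad\|z_v-z_w\|\le\sqrt\rho\,\|z_w\|.$$
So $|r_w/r_v-1|$, $\|\hat y_w-\hat y_v\|$ and $\|\hat z_w-\hat z_v\|$ are all $O(\sqrt\rho)$. In particular $\langle\hat z_v,\hat z_w\rangle^2\ge1/2$. By spreading and $\eta\ge1$, each $v$ has at most $2Q$ such vertices $w$.

Lemma 4.1 therefore applies, with $\tau=\varepsilon/12$, to the family $r_v\hat y_v$ and to the family $r_v\hat z_v$. Call the outputs $Y_v$ and $Y'_v$. Both have error at most $\varepsilon r_v/4$ and Lipschitz constant $A=O_\varepsilon(\sqrt L)$. We may take $A\ge1$.

Set $h_v=Y_v/\sqrt{\|Y_v\|}$ and $Z_v=Y'_v/\|Y'_v\|$. By (4), we have $\|h_v-y_v\|\le\|y_v\|/2$ and $\|Z_v-\hat z_v\|\le\varepsilon$. Also by (4),
$$\|h_u-h_v\|\,(\|h_u\|+\|h_v\|)\le4A\,d(u,v),\qquad r_u\|Z_u-Z_v\|\le4A\,d(u,v).\tag{5}$$

*Restoring sparsity.* Define a vector $\beta\ge0$ by
$$\beta(i)^2=\frac1{64m}\sum_v\eta_vh_v(i)^2,$$
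and let $p_v=(h_v-\beta)_+$ coordinatewise. By Markov's inequality, $\eta(\{v:p_v(i)>0\})\le64m$ for every $i$.

Since $\|h_v\|\le2\|y_v\|$, we have $\|\beta\|\le\frac14\sqrt{M/m}$. Since the $y_v$ are nonnegative,
$$\sum_v\eta_v\langle y_v,p_v\rangle\ \ge\ \sum_v\eta_v\langle y_v,h_v\rangle-\Big\langle\sum_v\eta_vy_v,\beta\Big\rangle\ \ge\ \frac M2-\frac M4.$$
Cauchy–Schwarz gives $\sum_v\eta_v\|p_v\|^2\ge M/16$. Moreover, $\|p_u-p_v\|\le\|h_u-h_v\|$ and $\|p_v\|^2\le\|h_v\|^2\le4r_v$.

*Choosing a level set.* Let $T_{i,t}=\{v:p_v(i)^2>t\}$ for $t>0$. Each of these sets has $\eta(T_{i,t})\le64m$. Write $\int$ for summation over $i$ and integration over $t$. Then
$$\int\eta(T_{i,t})\ge M/16,\qquad\int|T_{i,t}|\le4\sum_vx_v.$$
By (5), an edge $uv$ inside $V$ contributes to $\int\operatorname{cost}(T_{i,t})$ at most
$$c_{uv}\big(\|p_u-p_v\|\,\|p_u+p_v\|+\|p_u\|^2\|Z_u-Z_v\|\big)\le20A\,c_{uv}d(u,v).$$
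An edge $vo$ contributes $c_{vo}\|p_v\|^2\le4c_{vo}d(v,o)$. Hence $\int\operatorname{cost}(T_{i,t})\le20A\mathcal E$.

One of the polynomially many nonempty level sets therefore satisfies
$$\frac{\operatorname{cost}(T)}{20A\mathcal E}+\frac{|T|}{4\sum_vx_v}\le\frac{32\,\eta(T)}M.$$
(If $\mathcal E=0$, all costs vanish and the first term is omitted.) Now use $M\ge X/\kappa_j$. ∎

The vectors $Z_v$ let us split $T$ further.

**Lemma 4.3.** For $\lambda\ge1$, one can sample a partition of $T$ such that $\mathbb E\sum_P\delta(P)\le2\sqrt\lambda\operatorname{cost}(T)$, and any $u,v\in T$ share a part with probability at most $\exp(-\lambda\|Z_u-Z_v\|^2/8)$.

Suppose further that the parts receive nonnegative gains whose sum is always at most $g_0>0$ and has expectation at least $g_0/4$. Then, with constant probability, some part $P$ of positive gain satisfies
$$\delta(P)/\operatorname{gain}(P)=O\big(\sqrt\lambda\,\operatorname{cost}(T)/g_0\big).$$

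**Proof.** We use correlated sampling, as in [20]. Let $f_v$ be the density of the Gaussian $N(\sqrt\lambda Z_v,I)$, and let $\bar f$ be the average of these densities over $T$. Draw independent pairs $(\xi_i,t_i)$, with $\xi_i\sim\bar f$ and $t_i$ uniform in $[0,|T|]$. Assign $v$ to the first $i$ with $t_i\le f_v(\xi_i)/\bar f(\xi_i)$. The expected number of draws for each vertex is $|T|$.

Vertices $u,v$ share a part with probability $\int\min(f_u,f_v)/\int\max(f_u,f_v)$. This is at most
$$\int\sqrt{f_uf_v}=\exp(-\lambda\|Z_u-Z_v\|^2/8).$$
They are separated with probability at most $\int|f_u-f_v|\le\sqrt\lambda\|Z_u-Z_v\|$, by Pinsker's inequality. This gives the bound on the boundaries.

The total gain is at least $g_0/8$ with probability at least $1/7$. The total boundary exceeds $14$ times its expectation with probability at most $1/14$. Averaging over the parts proves the last claim. ∎

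## 5. Weighted small-set expansion

**Theorem 5.1.** Fix $\varepsilon\in(0,1]$. There is a factor $\alpha_s=O_\varepsilon(\log^{5/6}s)$ and an algorithm with the following guarantee. The input is a rooted graph, vertex profits $\omega\ge0$, an integer $s\ge2$ and a number $H>0$. If some $S\subseteq V$ has $|S|\le s$ and $0<\omega(S)\le H$, the algorithm returns $P\subseteq V$ with
$$|P|\le(1+\varepsilon)s,\qquad0<\omega(P)\le6H,\qquad\frac{\delta(P)}{\omega(P)}\le\alpha_s\frac{\delta(S)}{\omega(S)}.$$

By guessing, decrease $H$ so that $H/2\le\omega(S)\le H$. Guess a bound $B$ for $\delta(S)$, and merge all vertices with $\omega_v>H$ into the root. For a large constant $C_0$, put
$$\Gamma=C_0s^2,\qquad\eta_v=1+\Gamma\omega_v/H,\qquad Q=2\Gamma.$$
Find a configuration satisfying
$$z\text{ is }(\mathbf 1,s)\text{-spread and }(\eta,Q)\text{-spread},\qquad\sum_vx_v\le2s,\qquad X\ge\Gamma/2,\qquad\mathcal E\le2B.\tag{P}$$
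The matrix $G_S$ is strictly feasible for (P). Theorem 5.1 now follows from the next lemma with $\gamma=\varepsilon/2$.

**Lemma 5.2.** Let $z$ satisfy (P), fix $\gamma\in(0,1/2]$, and put $A_v=\{w:\|\hat z_w-\hat z_v\|\le\gamma\}$. Then $|A_v|\le(1+\gamma)s$ for all $v$, and one can find a set $P$ with
$$|P|\le\max_v|A_v|+\gamma s,\qquad0<\omega(P)\le6H,\qquad\delta(P)/\omega(P)\le O_\gamma(\log^{5/6}s)\,B/H.$$

**Proof.** For $w\in A_v$ we have $\langle\hat z_v,\hat z_w\rangle^2\ge1-\gamma^2$. The two spreading constraints give $|A_v|\le(1+\gamma)s$ and $\eta(A_v)\le2Q$.

Apply Proposition 4.2 with accuracy $\gamma/4$ and
$$L=\ln Q=O(\log s),\qquad J=1,\qquad\Lambda=L^{2/3},\qquad q=L^{1/3}.$$
Then $\kappa_0=18$ and $m_0=Qe^{2\Lambda}$, while $\kappa_1=6L^{1/3}$ and $m_1=Qe^{-\Lambda}$.

The resulting set satisfies $|T|\le O(\kappa_js/\Gamma)\,\eta(T)$. This is at most $\eta(T)/2$ if $C_0$ is large enough. Hence $\omega(T)\ge H\eta(T)/(2\Gamma)$, and
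$$\operatorname{cost}(T)/\omega(T)\le O_\gamma(\kappa_j\sqrt L)\,B/H.\tag{6}$$
We also have $\eta(T)\le64m_j$, and so $|T|=O(\kappa_jsm_j/Q)$. Thus $|T|\le Rs$ and $\eta(T)\le RQ$ for some $R\ge1$, where $R=O(e^{2\Lambda})$ if $j=0$ and $R=O(1)$ if $j=1$.

Partition $T$ by Lemma 4.3 with $\lambda=32\gamma^{-2}\ln(4R/\gamma)$. For both values of $j$,
$$\kappa_j\sqrt\lambda=O_\gamma(L^{1/3}).\tag{7}$$
Call a part $P$ *good* if $|P|\le\max_v|A_v|+\gamma s$ and $\eta(P)\le3Q$. A good part has $\omega(P)\le6H$.

Fix $v\in T$. Each $w\in T\setminus A_v$ has $\|Z_v-Z_w\|\ge\gamma/2$, so it joins the part of $v$ with probability at most $\gamma/(4R)$. The vertices of this kind that join have expected number at most $\gamma s/4$ and expected $\eta$-weight at most $Q/4$. By Markov's inequality, the part of $v$ is good with probability at least $1/2$.

Give each good part the gain $\omega(P)$, and give other parts gain zero. Lemma 4.3 with $g_0=\omega(T)$, together with (6) and (7), completes the proof. ∎

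## 6. Meeting size constraints exactly

Applying Theorem 5.1 greedily to reach an exact quota would lose another logarithmic factor. However, when the greedy process stalls, the current set is close to the optimum. One minimum cut computation can then remove the accumulated cost. In this section, $\alpha_s$ is the factor of Theorem 5.1 for $\varepsilon=1$.

**Lemma 6.1.** In a rooted graph, let $W\subseteq V$ and $\mu(U)=|U\cap W|$. Suppose we are given $s\ge2$, $\Delta\ge1$ and $B>0$ such that some $U^*\subseteq V$ has $|U^*|\le s$, $\mu(U^*)=\Delta$ and $\delta(U^*)\le B$. Then one can find $U\subseteq V$ with
$$\Delta\le\mu(U)\le25\Delta,\qquad\delta(U)=O(\alpha_sB).$$

**Proof.** The algorithm works in rounds with parameter $e=\Delta,\Delta/2,\Delta/4,\dots$. Each round starts with a set $U$ satisfying
$$\mu(U)<\Delta,\qquad\mu(U^*\setminus U)\le e.\tag{8}$$
Initially $U=\emptyset$. Condition (8) implies $\mu(U\triangle U^*)\le2e$.

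By a minimum cut computation, find $U'\subseteq V$ minimizing $\delta(U')+(B/e)\,\mu(U'\triangle U)$. Comparing with $U^*$ gives $\delta(U')\le3B$ and $\mu(U'\triangle U)\le3e$. Thus $\mu(U^*\setminus U')\le4e$ and $\Delta-4e\le\mu(U')\le4\Delta$.

While $\mu(U')<\Delta$, apply Theorem 5.1 with $\omega=\mathbf 1_{W\setminus U'}$ and $H=4e$. If the returned set has $\delta(P)\le(2\alpha_sB/e)\,\omega(P)$, add it to $U'$. Otherwise end the round. In that case the theorem implies $\mu(U^*\setminus U')<e/2$, so $U'$ satisfies (8) for the next round.

Condition (8) forces $e\ge1$, so some round reaches $\mu(U')\ge\Delta$. In that round, the last set added has profit at most $24e$, and the earlier ones have total profit at most $4e$. Hence $\mu(U')\le25\Delta$ and $\delta(U')\le3B+56\alpha_sB$. ∎

**Proof of Theorem 3.** For threshold minimum cut, let $W$ be the set of terminals. Guess $B$, try every value $\Delta$ for the number of terminals separated by the optimum, and apply Lemma 6.1 with $s=n$.

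For Min $r$-size $s$-$t$ cut, let $S$ be the optimal source side, and guess $B$. Find a source side $K$ minimizing $\delta(K)+(B/r)|K|$. Then $\delta(K)\le2B$ and $|K|\le2r$. If $|K|\le r$, return $K$.

Otherwise, root $G[K]$ at the source. The set $U^*=K\setminus S$ has boundary at most $B$ in $G[K]$. Apply Lemma 6.1 with all nonroot vertices as terminals and size bound $2r$, trying every value of $\Delta$. For $\Delta=|U^*|$, the set $K\setminus U$ is a source side of size at most $|K\cap S|\le r$. Its boundary is $O(\alpha_{2r}B)$. ∎

**Proof of Theorem 1.** Let $S$ be optimal. By trying all sizes, assume $|S|=s\ge2$; singletons are checked directly. Guess $B$, and take $\omega=\mathbf 1$, $H=s$ and $\gamma=10^{-3}$.

Run the ellipsoid method on (P), with one extra rule. Suppose it reaches a feasible $z$ for which some $A=A_v$ has $|A|>(1-\gamma)s$. Then
$$\sum_{w\in A}\langle\hat z_v,\hat z_w\rangle^2>(1-\gamma)(1-\gamma^2)s\ge(1-2\gamma)s.$$
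Record $A$, add the violated constraint that the configuration be $(\mathbf 1_A,(1-2\gamma)s)$-spread, and continue the same run. After polynomially many steps, one of two things happens.

*Case 1: we find a feasible $z$ with all $|A_v|\le(1-\gamma)s$.* Lemma 5.2 returns a set of size at most $s$ with the required expansion.

*Case 2: the ellipsoid has smaller volume than the ball around $G_S$.* By Section 2, an added constraint with $|S\cap A|\le(1-2\gamma)s$ holds throughout that ball. So some recorded $A$ has $|S\cap A|>(1-2\gamma)s$. Since $|A|\le(1+\gamma)s$, it satisfies $|S\triangle A|\le5\gamma s$. We try every recorded set.

For this $A$, let $K$ minimize $\delta(K)+B|K\triangle A|/(5\gamma s)$. Then $\delta(K)\le2B$ and $|K\triangle S|\le15\gamma s$. If $|K|\le s$, return $K$.

Otherwise apply Lemma 6.1 in $G[K]$ with $W=K$ and $U^*=K\setminus S$, again trying every $\Delta$. For $\Delta=|U^*|\le15\gamma s$ we obtain
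$$s/2\le(1-390\gamma)s\le|K\setminus U|\le s,\qquad\delta(K\setminus U)=O(\alpha_sB).$$
Return $K\setminus U$. ∎

## 7. Unique Games: proof of Theorem 2

Satisfiable games are solved by propagation, so assume $\mathrm{OPT}>0$. The *lifted graph* has vertex set $V\times[k]$. For every edge $uv$ and label $a$, it has an edge of weight $c_{uv}$ from $(u,a)$ to $(v,\pi_{uv}(a))$. An optimal labeling corresponds to a set $S$ in this graph with $\delta(S)=2\,\mathrm{OPT}$.

By Section 2, we can find a configuration on the lifted graph with $\mathcal E=O(\mathrm{OPT})$ such that, for every $v$,
$$\sum_ax_{v,a}\ge1,\qquad\sum_a\hat z_{v,a}\hat z_{v,a}^{\mathsf T}\preceq\tfrac32I.\tag{9}$$
For $a\ne a'$, the second condition implies $\langle\hat z_{v,a},\hat z_{v,a'}\rangle\le1/2$, and hence $\|\hat z_{v,a}-\hat z_{v,a'}\|\ge1$.

Let $\operatorname{vol}(v)$ be the contribution to $\mathcal E$ of the lifted edges incident to $\{v\}\times[k]$. Put $\varphi=\mathcal E/n$ and $\eta_v=1+\operatorname{vol}(v)/\varphi$, so that $\eta(V)=3n$. Give each $(v,a)$ the weight $\eta_v$. For large constants $C_1,C_2$, set
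$$L=C_1+\ln(5n),\quad\Lambda=L^{2/3},\quad q=2,\quad J=\lceil\log_2L\rceil,\quad\alpha=C_2J^{5/2}L^{5/6}.$$
Write $\delta_U$ for the boundary in $G[U]$.

**Claim.** For every nonempty $U\subseteq V$, one can find a nonempty $A\subseteq U$ with one of the following properties.

* **(a)** For some $g>0$, we have $\eta(A)\le e^{-g}\eta(U)$ and $\delta_U(A)\le(\alpha g/L)\,\varphi\,\eta(A)$.
* **(b)** We have a labeling of $A$ for which $\delta_U(A)$ plus the violated weight inside $A$ is at most $\alpha\varphi\,\eta(A)$.

*Proof.* Restrict the lifted graph and the configuration to $U\times[k]$. By (9), the restriction is $(\eta,Q)$-spread with $Q=\frac32\eta(U)$, and it has $X\ge\eta(U)$. Its objective value is at most $\varphi\,\eta(U)$. Proposition 4.2 with $\varepsilon=1/4$ gives $j$ and $T$ with
$$\operatorname{cost}(T)\le O(\kappa_j\sqrt L)\,\varphi\,\eta(T).$$

Let $n_v$ be the number of labels of $v$ in $T$, and let $U_t=\{v\in U:n_v>t\}$ for $t\ge0$. At least $|n_u-n_v|$ lifts of an edge $uv$ leave $T$. Therefore
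$$\int_0^\infty\delta_U(U_t)\,dt\le\delta(T),\qquad\int_0^\infty\eta(U_t)\,dt=\eta(T),\qquad\eta(U_t)\le\frac{\eta(T)}{\max(1,t)}.\tag{10}$$

*Case $j\ge1$.* Put $g=2^{j-2}\Lambda$. Since $C_1$ is large, $\eta(T)\le96e^{-2g}\eta(U)\le e^{-g}\eta(U)$. By (10), some nonempty $U_t$ has
$$\delta_U(U_t)/\eta(U_t)\le O(J2^j\sqrt L)\,\varphi=O(JL^{-1/6}g)\,\varphi.$$
This gives (a).

*Case $j=0$.* Put $R=96e^{(J+2)\Lambda}$, so that $\eta(T)\le Re^{-\Lambda}\eta(U)$.

First suppose $\sum_v\eta_v(n_v-R)_+\ge\eta(T)/4$. Integrating over $t\ge R$, we find a nonempty $U_t$ with $\eta(U_t)\le e^{-\Lambda}\eta(U)$ and $\delta_U(U_t)/\eta(U_t)=O(J^2\sqrt L)\,\varphi$. This gives (a) with $g=\Lambda$.

Otherwise, the vertices with $n_v\le2R$ account for at least half of $\eta(T)$. Partition $T$ by Lemma 4.3 with $\lambda=32\ln(4R)=O(J\Lambda)$. Two labels of one vertex have $Z$-distance at least $1/2$, so they share a part with probability at most $1/(4R)$.

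For a part $P$, let $A_P$ be the set of vertices with exactly one label in $P$, and give them those labels. If $n_v\le2R$, each label of $v$ in $T$ is the only label of $v$ in its part with probability at least $1/2$. So $\sum_P\eta(A_P)$ has expectation at least $\eta(T)/4$, and it never exceeds $\eta(T)$.

Every edge of $G[U]$ that leaves $A_P$, or is violated inside $A_P$, has a lift leaving $P$. Apply Lemma 4.3 with gains $\eta(A_P)$. It yields a part with
$$\delta(P)/\eta(A_P)=O(\sqrt{J\Lambda}\cdot J^2\sqrt L)\,\varphi,$$
which gives (b). ∎

Start with $U=V$. Apply the claim and discard the edges between $A$ and $U\setminus A$. In case (a), recurse on both sets. In case (b), keep the labels of $A$ and recurse on $U\setminus A$. There are at most $2n$ steps.

Charge the discarded and violated weight of each step to the vertices of $A$, in proportion to $\eta$. Each vertex is charged once in case (b). Whenever it is charged in case (a), the weight of its current set drops by a factor of at least $e^g$, so its values of $g$ sum to at most $\ln(3n)\le L$. The total cost is at most
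$$2\alpha\varphi\,\eta(V)=6\alpha\mathcal E=O(\alpha)\,\mathrm{OPT}.\qquad∎$$

## 8. Balanced partitioning: proof of Theorem 4

We use the covering and uncrossing scheme of Bansal et al. [4]. Assume $\varepsilon\le1$, and put $\alpha=\alpha_s$. Guess a bound $B$ for the average boundary of the optimal parts in the min-sum case, or for their maximum boundary in the min-max case.

For any nonzero profits $\omega$, some optimal part has boundary-to-profit ratio at most $kB/\omega(V)$. Theorem 5.1 therefore gives a set $T$ with
$$|T|\le(1+\varepsilon)s,\qquad\omega(T)>0,\qquad\delta(T)\le\alpha kB\,\omega(T)/\omega(V).$$
In the min-max case, use the most profitable optimal part, and guess $H$ within a factor two of its profit. The bound $\omega(T)\le6H$ then also gives $\delta(T)\le12\alpha B$.

*Covering.* Let $N=\lceil\log_2n\rceil$, and start with $\omega=\mathbf 1$. Repeatedly find such a set $T$ and halve the profits in it. Set the profit of a vertex to zero once it has been covered $N$ times. All profits vanish after at most $nN$ steps.

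A step multiplies $\omega(V)$ by at most $1-\omega(T)/(2\omega(V))$, and $\omega(V)\ge2^{-N}$ before the last step. So the fractions $\omega(T)/\omega(V)$ sum to $O(N)$, and the chosen sets satisfy $\sum_i\delta(T_i)=O(\alpha kBN)$.

Order these sets randomly, and let $P_i$ consist of the vertices first covered by $T_i$. An edge is cut only if the first set meeting it contains exactly one endpoint. At least $N$ sets meet each edge, so the expected cut weight is at most $\sum_i\delta(T_i)/N=O(\alpha kB)$. Resample until the cut weight is at most twice this bound.

*Uncrossing (min-max only).* While some $\delta(P_i)>36\alpha B$, replace $P_i$ by $T_i$ and remove $T_i$ from all other parts. This preserves $P_j\subseteq T_j$ for all $j$. It lowers the cut weight by at least $\delta(P_i)-2\delta(T_i)\ge12\alpha B$, so it happens $O(k)$ times.

*Merging.* Choose $B'=O(\alpha B)$ with $\sum_i\delta(P_i)\le kB'$ and, in the min-max case, $\max_i\delta(P_i)\le B'$. Give $P_i$ the load $|P_i|/s+\varepsilon\delta(P_i)/B'$, omitting the second term in the min-sum case. Each load is at most $1+2\varepsilon$, and the total is at most $(1+\varepsilon)k$.

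Place the parts one at a time into the least loaded of $k$ bins. Each bin ends with load at most $2+3\varepsilon$, and hence has size at most $(2+3\varepsilon)s$. In the min-max case its boundary is $O(B'/\varepsilon)$. Merging does not increase the total cut. Rescaling $\varepsilon$ finishes the proof. ∎

## 9. Limited moves: proof of Theorem 5

We reduce the instance to $O(r^2)$ vertices at a constant-factor loss. We use two published results.

* **Kleinberg and Tardos [20].** There is a polynomial-time 2-approximation for labeling a graph so as to minimize the cut weight plus arbitrary nonnegative vertex-label costs.
* **Räcke [3].** For an $N$-vertex graph, one can sample in polynomial time a weighted tree whose leaves are the vertices, with the following property. For every set $A$, the minimum tree cut separating $A$ from the other leaves is at least $\delta(A)$, and its expectation is $O(\log N)\,\delta(A)$.

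Let $\ell_0$ be the initial labeling, let $\ell^*$ be optimal, and guess $B$. Apply the first result with price $B/r$ per move and a prohibitive price for moving terminals. This gives a labeling $\ell_1$ of cut weight at most $4B$ whose set $M$ of moved vertices has size at most $4r$.

Delete the edges cut by $\ell_1$ to obtain a graph $G'$. It suffices to find a feasible labeling of cost $O(B\log r)$ in $G'$. On sets containing no terminal, define
$$f(U)=\delta_{G'}(U)+(B/r)|U|.$$
This function is submodular and subadditive.

Let $Y=\{v:\ell^*(v)\ne\ell_1(v)\}$. Then $|Y|\le5r$, and every edge of $G'$ leaving $Y$ is cut by $\ell^*$. Hence $f(Y)\le6B$.

Using minimum cuts, compute the set $M'$ of vertices of $M$ that lie in some $U$ with $f(U)\le6B$. It contains $M\cap Y$. Then compute a minimizer $K$ of $f$ among the supersets of $M'$. Subadditivity gives $f(K)\le24rB$, so $|K|\le24r^2$. Submodularity gives
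$$f(Y\cap K)\le f(Y)+f(K)-f(Y\cup K)\le6B.$$

Let $\ell'$ equal $\ell^*$ on $Y\cap K$ and $\ell_1$ elsewhere. On $M$ it agrees with $\ell^*$. At every other vertex it agrees with $\ell^*$ or $\ell_0$. So it moves at most $r$ vertices. Its cost in $G'$ is at most $B+\delta_{G'}(Y\cap K)\le7B$.

We may therefore contract each vertex outside $K$ into the terminal of its $\ell_1$-label, and reduce the budget by $|M\setminus K|$. If $K$ is empty, we are done.

Labels outside $\ell_0(K)\cup\ell_1(K)$ are unnecessary. Their terminals have no edges to $K$ in $G'$, so replacing all such labels on $K$ by one label from $\ell_1(K)$ increases neither the cost nor the number of moves. The remaining instance has $O(r^2)$ vertices and optimum at most $7B$.

Sample Räcke's tree for this instance. The cheapest extension of a leaf labeling to the tree costs at least half, and at most all, of the sum of the minimum tree cuts isolating its label classes. It therefore dominates the graph cost, and exceeds it by a factor $O(\log r)$ in expectation.

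On the tree, dynamic programming finds the best labeling within the budget. A state records a node, its label, and the number of moved leaves below it. The resulting leaf labeling is feasible and has expected cost $O(B\log r)$. ∎
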